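\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbF}{\mathbb{F}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calJ}{\mathcal{J}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\calX}{\mathcal{X}}
\newcommand{\Co}{\mathrm{Co}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\NS}{\operatorname{NS}}
\newcommand{\Aut}{\operatorname{Aut}}
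\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\dto}{\dashrightarrow}

\begin{document}
\title[A symplectic tenfold]{A symplectic tenfold with an action of the Conway group $\Co_3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F$ be the Klein cubic form in five variables over a field of
characteristic $3$. As $\ell$ runs over the linear forms, the intermediate
Jacobians of the cubic threefolds $F=\ell^3$ form a symplectic variety of
dimension ten. Birationally, it is a reduction of a hyperk\"ahler manifold of
O'Grady's type. We prove that the Conway group $\Co_3$ acts faithfully on this
variety by symplectic birational automorphisms. No manifold of this type has
such an action in characteristic zero.
\end{abstract}
\maketitle

\section{Introduction}

Let $V$ be a smooth variety with a symplectic form. A birational automorphism
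of $V$ is called \emph{symplectic} if it preserves the form. For K3 surfaces
and their analogues in higher dimension, finite groups of such automorphisms
are closely related to subgroups of the isometry group $\Co_0$ of the Leech
lattice. The smaller the sublattice fixed by the subgroup, the larger the
subgroup can be.

By Mukai's theorem \cite{Mu}, the groups that occur for complex K3 surfaces
fix a sublattice of rank at least $5$. The bound is $4$ for automorphisms of
complex manifolds of $K3^{[n]}$ type \cite{Hu}. It is $3$ for O'Grady's
ten-dimensional type $OG10$ \cite{OG}, if the group acts trivially on the
discriminant group \cite{MM}. Positive characteristic allows more. Dolgachev
and Keum \cite{DK} determined the symplectic groups of K3 surfaces of order
divisible by $11$. The largest are $M_{11}$ and $M_{22}$, which were realized
in characteristic $11$ by Kond\=o \cite{Ko} and fix a sublattice of rank $3$.
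Ohashi and Sch\"utt \cite{OS} classified the groups for the K3 surfaces of
Artin invariant $1$ in all characteristics, and there the rank is always at
least $3$. See \cite{WZ} for recent work on wild groups.

Here we give an example in which the rank is $1$. The group is the stabilizer
of a Leech vector of norm $6$, the sporadic simple group $\Co_3$ of order
$495\,766\,656\,000$. Let $k=\overline{\bbF}_3$ and let
\begin{equation}\label{klein}
F=x_0^2x_1+x_1^2x_2+x_2^2x_3+x_3^2x_4+x_4^2x_0
\end{equation}
be Klein's cubic invariant of $L_2(11)$. The linear forms $\ell$ for which the
cubic threefold $F=\ell^3$ is smooth form the complement $B$ of eleven
hyperplanes in $\mathbb A^5$. Let
$$\pi:J\to B$$
be the family of intermediate Jacobians of these threefolds, that is, of the
Albanese varieties of their surfaces of lines. It has dimension $10$.

\begin{theorem}\label{main}
The variety $J$ has a symplectic form $\omega$, and the group $\Co_3$ acts
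faithfully on $J$ by birational automorphisms that preserve $\omega$.
In addition:
\begin{itemize}
\item[(i)] The fibres of $\pi$ are Lagrangian, and $\omega$ is regular on every
smooth variety birational to $J$. Every $m$-canonical form that is regular on
all these varieties is a constant multiple of $\nu^m$, where $\nu$ is the
Pfaffian of $\omega$.
\item[(ii)] $J$ is the special fibre of a smooth scheme over a discrete
valuation ring of characteristic $0$, whose geometric generic fibre is
birational to a manifold of type $OG10$.
\end{itemize}
\end{theorem}

The action is regular on a dense open subset of $J$. We do not construct a
smooth projective model of $J$.

\begin{corollary}\label{cor}
The sporadic groups $M_{11}$, $M_{12}$, $M_{22}$, $M_{23}$, $HS$, $McL$ and
$\Co_3$ act faithfully and symplectically on a dense open subset of $J$. The
group $\Co_3$ has no faithful birational action on a complex manifold of type
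$OG10$.
\end{corollary}

The variety $J$ is the reduction of the intermediate Jacobian fibrations of
Donagi--Markman and Laza--Sacc\`a--Voisin \cite{DM,LSV} at the cubic fourfold
$w^3=F$. The group $\Co_3$ acts on the space of lifts of the corresponding
period point. As in Kond\=o's work, this comes from the Leech lattice; the
hyperbolic lattice that we need is the complement of $A_2$ in
$\mathrm{II}_{1,25}$, of the kind studied by Borcherds \cite{Bo}. No Torelli
theorem is available for $J$, and the action does not lift. We therefore lift
each element of the group to a birational map between two \emph{different}
lifts of $J$. The main work is to show that such maps specialize, and that the
result does not depend on the lifts. For the first point we use Beauville's
relation \cite{B2} between bundles on cubic threefolds and sheaves on a K3
surface.

\bigskip{\it Notation}

\medskip
$U$ is the hyperbolic plane. Root lattices and the Leech lattice are negative
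definite, and a root is a vector of square $-2$. We put $G=\Co_3$ and
$W=W(k)$. The Pfaffian $\omega^5/5!$ of a $2$-form in ten variables has
integer coefficients, so it is defined in characteristic $3$.

For a smooth cubic threefold $T$ in characteristic $\ne2$, the surface of
lines $\Phi(T)$ is smooth and connected with $h^1(\calO)=5$, and a general line
has trivial normal bundle. The Albanese variety of $\Phi(T)$ is isomorphic to
the Prym variety of $T$ and parametrizes the $1$-cycles of degree $0$ modulo
rational equivalence \cite{AK,Mur}. With its principal polarization it
determines $T$ \cite{B1}.

\section{The Klein cubic and the surface $X$}

\begin{definition}
A \emph{sextic} is a K3 surface $X$ with a nef class $H$ of square $6$, which
maps $X$ birationally onto a complete intersection
$\bar X=\{q=c=0\}\subset\bbP^4$ of a quadric and a cubic. We require that
$\bar X$ lie on a smooth cubic. Let $B(X)$ be the space of linear forms
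$\lambda$ such that $T_\lambda=\{c+\lambda q=0\}$ is smooth. These threefolds
are the smooth hyperplane sections of the singular cubic fourfold
$$Y(X)=\{c+tq=0\}\subset\bbP^5 .$$
Let $\Phi\to B(X)$ be the family of surfaces of lines, $J(X)\to B(X)$ its
Albanese scheme, and $J^d(X)$ the torsor of cycles of degree $d$.
\end{definition}

Let $\zeta\in k$ be a primitive $11$-th root of unity. We have
$\partial F/\partial x_i=x_{i-1}^2-x_ix_{i+1}$. At a zero of $dF$ in $\bbP^4$
no coordinate vanishes, and the zero scheme is a subgroup of order $11$ of the
torus. So $F$ has eleven critical points, all nondegenerate, represented by
$$v_j=(\zeta^{j},\zeta^{9j},\zeta^{4j},\zeta^{3j},\zeta^{5j}),\qquad
F(v_j)=-1,\qquad j\in\bbZ/11 .$$
The threefold $F=\ell^3$ is singular exactly at the points $v_j$ with
$\ell(v_j)=-1$.

The exponents are the squares modulo $11$. Hence the vectors $(\ell(v_j))_j$
form the self-orthogonal ternary Golay code of length $11$, dimension $5$ and
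minimal weight $6$, tensored with $k$ \cite{CS}. In particular, any six of the
$v_j$ span $k^5$. The form $\ell_0=\sum x_i$ takes the value $-1$ at $v_0$, and
the values of the two Gauss periods, which are $0$ and $-1$, at the other
$v_j$. We call the set $\{j:\ell_0(v_j)=-1\}$ and its translates
\emph{blocks}. A block has six elements and two blocks have three in common.

\begin{lemma}\label{golay}
\begin{itemize}
\item[(i)] Any five of the vectors $v_j$ in a block are independent.
\item[(ii)] The incidence vectors in $\bbF_3^{11}$ of any six blocks span a
space of dimension $5$.
\item[(iii)] Only finitely many smooth threefolds $F=\ell^3$ are isomorphic to
a given one.
\end{itemize}
\end{lemma}

\begin{proof}
The six vectors span $k^5$, and their sum is zero because the code is
self-orthogonal. This gives (i). The forms that define the blocks make up the
orbit of $\ell_0$ under $\mu_{11}$. In the dual coordinates they are the
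vectors $v_{-j}$, so any six of them span, and (ii) follows. An isomorphism as
in (iii) is linear and preserves $dF$ up to a scalar. It permutes the eleven
critical points, which contain a projective frame by (i).
\end{proof}

Let $Y\subset\bbP^5$ be the cubic fourfold $w^3=F(x)$. Choose coordinates
$(t,y_0,\dots,y_3)$ on $k^5$ with $v_0=(1,0,\dots,0)$. Then
$F=-t^3+tq(y)+f(y)$ with $q$ nondegenerate. With $z=w+t$, the equation of $Y$
is $z^3=tq+f$. Put
$$\bar X=\{q(y)=0,\ z^3=f(y)\}\subset\bbP^4 .$$
This is an inseparable triple cover of a smooth quadric surface. Its singular
points lie over the critical points of $f$ on the quadric. These are the
projections of the ten points $v_j$, $j\neq0$, and they are nondegenerate. So
$\bar X$ has ten singular points of type $A_2$, as in \cite{SZ}.

From now on $X$ denotes the minimal resolution of $\bar X$, unless another
sextic is specified, and $N=\Pic(X)$. We have $Y(X)=Y$. A section of $Y$ by a
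hyperplane that does not involve $w$ is singular, since
$c_3(\Omega_{\bbP^3}(3))\ne0$. Thus $J(X)=J$.

\begin{proposition}\label{surface}
The surface $X$ is supersingular with Artin invariant $1$, and $H\cdot N=3\bbZ$.
\end{proposition}

\begin{proof}
The two rulings give classes $f_1,f_2$ with $H=f_1+f_2$. With the exceptional
curves they span $N_0=U(3)\oplus A_2^{10}$, of rank $22$ and discriminant
$-3^{12}$. The class $(f_1-f_2)/3$ and generators for the ten copies of $A_2$
are orthogonal elements of square $-2/3$ in $N_0^\vee/N_0$. They span a space
$\bbF_3^{11}$. We index its coordinates by $\bbZ/11$, with $0$ for
$(f_1-f_2)/3$.

Let $\beta$ be one of the six blocks containing $0$. The corresponding
hyperplane section of $Y$ has an equation $z=m(y)$. The curve $f=m^3$ on the
quadric has arithmetic genus $4$ and five nodes, so it is reducible. A line
among its components would contain three of the nodes, and a conic would
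contain four. Both contradict Lemma \ref{golay}(i). So the curve is a union of
two twisted cubics through the five nodes. One of them gives a smooth curve on
$\bar X$ through five singular points. Its strict transform has degrees $1$ and
$2$ with respect to $f_1,f_2$, and its class $c_\beta\in N/N_0$ is a vector of
$\bbF_3^{11}$ with support $\beta$.

Normalize the coordinate $0$ of each $c_\beta$ to be $1$. Two of these vectors
are orthogonal and their supports have three common elements, so they agree
there. After changing signs of coordinates, they are the incidence vectors of
the blocks. By Lemma \ref{golay}(ii), they generate an overlattice of $N_0$ of
discriminant $-9$. This is all of $N$, since there is no even unimodular
lattice of signature $(1,21)$. All our generators have degree $0$ or $3$.
\end{proof}

\begin{lemma}\label{line}
Every hyperplane section $T$ of $Y$, over any algebraically closed extension
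of $k$, contains a line in its smooth locus.
\end{lemma}

\begin{proof}
A plane in $Y$ would give, by projection, a line or a conic in $\bar X$. By
Proposition \ref{surface}, $T$ contains no plane. Let $\Sigma$ be its singular
locus. If $\Sigma$ is finite, take a line on a general hyperplane section of
$T$. Otherwise let $C\subset\Sigma$ be an irreducible curve. The secants of
$\Sigma$ lie in $T$. Hence either $C$ is a line and $\Sigma=C$, or $C$ spans
$\bbP^4$.

In the first case $T$ has an equation $x_0q_0+x_1q_1+c=0$, where $q_0,q_1,c$
are forms in the three other variables. They have no common zero, as $T$
contains no plane. So $q_0$ and $q_1$ are coprime on a general line in
$\bbP^2$, and there $c=-m_0q_0-m_1q_1$ with linear forms $m_i$. The graph
$x_i=m_i$ is a line in $T$ disjoint from $C$.

In the second case a general hyperplane section of $T$ is singular at four
independent points and contains no plane. It is therefore the Cayley cubic
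$(x_0+x_1)x_2x_3+(x_2+x_3)x_0x_1=0$. This surface, and hence $T$, is smooth
along the line $x_0+x_1=x_2+x_3=0$.
\end{proof}

Let $L$ be either the lattice $N_H=H^\perp\subset N$ or the primitive
cohomology of a complex sextic. The $2$-part of its discriminant group is
generated by an element of order $2$ and square $1/2$. So $\bbZ\delta\oplus L$,
where $\delta^2=-2$, has a unique even overlattice of index $2$. Let $L^\sharp$
be the sum of $U$ and this overlattice. We fix a vector $a\in U$ with $a^2>0$
and put
$$\calN=N_H^\sharp .$$
It is an even lattice of signature $(1,23)$ and discriminant $-3$. These
properties determine it up to isometry \cite{Ni}.

The cyclic permutation of the variables in \eqref{klein} fixes $v_0$ and
induces an automorphism $s$ of $X$ of order $5$. It acts on $\calN$, fixing $U$
and $\delta$.

\begin{lemma}\label{lattice}
There are an action of $G$ on $\calN$ and a $G$-invariant vector $h$, with
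$h^2=2$ and $h\cdot a>0$, such that:
\begin{itemize}
\item[(i)] $s$ is an element of $G$;
\item[(ii)] the projection of $h$ to $N_H\otimes\bbQ$ is a nonzero multiple of
a primitive class $\rho\in N_H$ with $3\nmid\rho^2$;
\item[(iii)] $mH+\rho$ is ample for large $m$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $v$ be a Leech vector of square $-6$, with stabilizer $G$. The lattice
$\bbZ h\oplus v^\perp$, where $h^2=2$, has an even overlattice $\calN'$ of index
$2$. It is isometric to $\calN$ and $G$ acts on it.

The automorphism $s$ fixes $f_1,f_2$ and has two orbits on the ten singular
points. So its coinvariant lattice $S$ has rank $16$. It acts trivially on
$N^\vee/N=(\bbZ/3)^2$. By \cite[Sections 3 and 4]{OS}, it is symplectic, and
$S$ with its action is the coinvariant lattice of an element of $\Co_0$. There
is one conjugacy class of elements of order $5$ in $\Co_0$ with coinvariant
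lattice of rank $16$. It meets $M_{23}\subset G$, and $S^\vee/S=(\bbZ/5)^4$. So
$S$ is primitively embedded in both $\calN$ and $\calN'$. The two complements
are indefinite of rank $8$, with the same discriminant form, of length $4$. By
\cite[Theorem 1.14.2]{Ni}, there is an isometry $\calN'\cong\calN$ that is the
identity on $S$. This gives (i). We may still change the isometry by anything
that commutes with $s$.

Let $e,e'$ be the isotropic basis of $U$, and let $h'$ be the component of $h$
in $U^\perp$. For an $s$-invariant $u\in U^\perp$, the transvection
$$x\mapsto x+(x\cdot e)u-(x\cdot u)e-\tfrac12u^2(x\cdot e)e$$
commutes with $s$ and changes $h'$ by $(h\cdot e)u$. If $3$ divides both
$h\cdot e$ and $h\cdot e'$, the choice $u=h'$ makes $h\cdot e'$ prime to $3$.
So, after exchanging $e$ and $e'$ if necessary, we may assume
$3\nmid h\cdot e$. Then we can make $h'$ congruent modulo $3$ to the sum of an
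$s$-orbit of exceptional curves, which has square $-10$. This gives (ii). A
change of sign gives $h\cdot a>0$.

The lattice $h^\perp\cong v^\perp$ has no roots, so $\rho$ is orthogonal to no
root of $N_H$. A unique element of the Weyl group of $N_H$ makes $\rho$
positive on all exceptional curves. By uniqueness it commutes with $s$.
Applying it gives (iii).
\end{proof}

Let $P\subset\calN$ be the saturation of $U+\bbZ\delta+\bbZ h$. It has rank $4$
and its discriminant is prime to $3$.

\section{The symplectic form}

Let $X$ be a K3 surface, with a $2$-form $\omega_X$, over a field or a discrete
valuation ring in which $2$ is invertible. Let $S$ be a localization of a
smooth affine scheme and $E$ a perfect complex on $X\times S$. The class
$\mathrm{ch}_2(E)\in H^2(\Omega^2_{X\times S})$ has a component in
$H^2(\calO_X)\otimes H^0(\Omega^2_S)$. Pairing it with $\omega_X$ gives a
$2$-form $\omega_E$ on $S$. This construction is additive in $E$, commutes with
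pull-back, and is unchanged by twisting with line bundles. We fix the sign so
that the structure sheaf of a section $x$ gives $x^*\omega_X$. For stable
sheaves we get Mukai's nondegenerate form, up to a unit
\cite[Chapter 10]{HL}. A sheaf over the function field of $S$ extends over
every point of codimension $1$, so its form is regular on $S$.

Let $X$ be a sextic in characteristic $0$ or $3$. For a line $l\subset T_\lambda$,
take the derived pull-back of $\calO_l$ under $X\to T_\lambda$. This gives a
$2$-form $\eta$ on $\Phi$.

\begin{lemma}\label{rank}
The form $\eta$ vanishes on each surface $\Phi(T)$. On the third fibre power of
$\Phi$ over $B(X)$, the form $\eta_1+\eta_2+\eta_3$ has rank at least $10$ at a
general point of each fibre.
\end{lemma}

\begin{proof}
The first assertion holds because $H^2(T,\calO_T)=0$. The map from the
universal line to $T$ is \'etale along a general line $l$. So the preimage of
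$\bar X$ is generically reduced and of degree $2$ over $\Phi(T)$, and $l$ meets
$\bar X$ in two distinct smooth points.

For a pair $Z\in X^{[2]}$ near this one, spanning a line $l_Z$, write
$c=-\mu_Zq$ on $l_Z$. Then $\Phi$ is given by the equation
$\lambda|_{l_Z}=\mu_Z$, and $\eta$ is the pull-back of the symplectic form of
$X^{[2]}$. Thus $\Phi(T)$ is a Lagrangian surface in $X^{[2]}$. A tangent vector
$(\dot Z,\dot\lambda)$ of $\Phi$ with $\dot\lambda|_l\neq0$ has $\dot Z$ not
tangent to this surface, so it pairs nontrivially with a vertical vector. Three
general lines of $T$ span $\bbP^4$. At such a triple the vertical subspace is
isotropic, and every nonzero $\dot\lambda$ pairs nontrivially with it.
\end{proof}

In characteristic $0$, the sum of the forms $\eta$ over a cycle of lines
depends only on its class in $K_0(T)\otimes\bbQ$, hence only on its rational
equivalence class. So we get $2$-forms $\omega_d$ on $J^d(X)$, compatible with
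addition and regular on all smooth models. Put $\omega=\omega_0$ and let $\nu$
be its Pfaffian. The fibres are isotropic. Translation by a local section
changes $\omega_d$ by a form from the base, so it preserves the Pfaffian. By
Lemma \ref{rank}, $\omega$ is a symplectic form. In particular $J(X)$ is not
uniruled.

The next lemma is due to Beauville \cite[Section 9]{B2} for a general sextic.

\begin{lemma}\label{instanton}
Let $X$ be a sextic in characteristic $0$ with an ample class $A$. Then
$J^2(X)$ is birational to a component of the moduli space of $A$-stable sheaves
$E$ on $X$ of rank $2$ with $c_1=0$, $c_2=4$, in such a way that
$\omega_2=-\omega_E$.
\end{lemma}

\begin{proof}
On a smooth cubic threefold $T$, the class $c_2$ maps the moduli space of
stable bundles $E_T$ of rank $2$ with $c_1=0$, $c_2=2$ birationally onto
$J^2(T)$. Each of them has a resolution
$$0\to\calO_{\bbP^4}(-2)^6\to\calO_{\bbP^4}(-1)^6\to E_T\to0 .$$
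These are results of Markushevich, Tikhomirov, Iliev and Druel; see \cite{B2}.
Let $E$ be the pull-back of $E_T$ to $X$. Restricted to the quadric $q=0$, the
resolution becomes one of $E_T|_{\bar X}$. It shows that $H^0(E)=0$ and that
$\Hom(E,E')=\Hom(E_T,E'_{T'})$. So $E$ is simple and determines $T$ and $E_T$.

Suppose $L\subset E$ is a saturated subsheaf of rank $1$ with $L\cdot A\ge0$.
The quotient is $L^{-1}\otimes I_Z$, and $L^2=\operatorname{length}Z-4$.
Neither $L$ nor $L^{-1}$ is effective. So $L^2=-4$ and $Z$ is empty. As $E$ is
simple, $h^0(L^{\otimes2})=0$, and also $h^0(L^{\otimes-2})=0$. Hence
$h^1(L^{\otimes2})=6$, and these bundles form countably many families of
dimension at most $5$. Thus the general $E$ is stable. Both spaces have
dimension $10$.
\end{proof}

We return to the surface $X$ of Section 2. Let $R$ be a complete discrete
valuation ring with fraction field $K$ of characteristic $0$ and algebraically
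closed residue field $k'\supset k$. Let $\calX$ be a lift to $R$ of $X_{k'}$,
together with $H$ and an ample class $A$. The projective model lifts as well,
and we get smooth $R$-schemes $\calJ=J(\calX)$ and $\calJ^d$.

Call a valuation of a function field over $K$ \emph{smooth} if its ring is the
local ring of a smooth $R$-scheme at a generic point of the special fibre. The
special fibre of $\calJ$ defines a smooth valuation $v$ of $K(\calJ)$.

\begin{proposition}\label{unique}
The form $\omega$ is regular at every smooth valuation of $K(\calJ)$, and $v$
is the only one at which $\nu$ does not vanish. The reduction of $\omega$ is a
symplectic form on $J_{k'}$, independent of $\calX$ up to a scalar, with the
properties in Theorem \ref{main}(i).
\end{proposition}

\begin{proof}
\emph{Step 1. The moduli space.} Consider the stack of Gieseker semistable
sheaves on $\calX/R$ with the invariants of Lemma \ref{instanton}. Obstructions
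lie in the traceless part of $\Ext^2$. So the stack is locally defined by
equations with expected relative dimension $9$, and it is smooth at simple
sheaves. A sheaf that is not simple is a direct sum or a self-extension of
sheaves of rank $1$. Each of these is the ideal of two points or a line bundle
of square $-4$. Such sheaves form a substack of dimension at most $6$ in each
fibre. Hence the stack is a flat local complete intersection with normal
fibres.

Let $\calM$ be the component of the projective moduli space \cite{La} given by
Lemma \ref{instanton}. Its generic fibre is geometrically irreducible. So its
special fibre $\calM_0$ is connected, and by normality of the stack it is
irreducible. The strictly semistable locus in $\calM_0$ has dimension at most
$8$.

\emph{Step 2. Regularity.} Let $u$ be a smooth valuation of $K(\calJ)$. It has
a centre $b$ on the space $\check\bbP^5_R$ of all hyperplane sections of
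$Y(\calX)$. A line in the smooth locus of a cubic threefold has normal bundle
with $H^1=0$. By Lemma \ref{line}, there is a family of lines $\sigma$ over an
\'etale neighbourhood of $b$. Over this neighbourhood, translation by $2\sigma$
identifies $\calJ$ and $\calJ^2$ birationally, and
\begin{equation}\label{transl}
\omega_2=\omega+2\sigma^*\eta .
\end{equation}
Extend $u$ along this \'etale map. By Lemma \ref{instanton} we get a point of
$\calM$. It comes from a sheaf $E$ over an extension of degree at most $2$,
because the Brauer obstruction is represented by the fibre at a $K$-point of
$\calX$, which has rank $2$. The residue characteristic is $3$. So, after a
quadratic extension of $K$ if necessary, the extended valuation $u'$ is \'etale
over $u$. The forms $\omega_E$ and $\sigma^*\eta$ are regular at $u'$, and hence
$\omega$ is regular at $u$.

Taking $u=v$, we see that the forms $\omega_d$ are regular on $\calJ^d$. By
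Lemma \ref{rank} their reductions are symplectic. They are determined by
$\eta$, because the sum map from a high power of a variety to its Albanese
variety is generically smooth.

\emph{Step 3. Uniqueness.} Suppose that $\nu$ does not vanish at $u$. By
Langton's theorem \cite[Theorem 2.B.1]{HL}, $E$ extends over $u'$ with
semistable reduction $E_0$. By \eqref{transl}, the form $\omega_{E_0}$ has rank
$10$.

Over the separable closure of the residue field, a stable sheaf of rank $2$ is
simple, since $2$ is prime to the characteristic. It is then geometrically
stable \cite[Lemma 1.5.10]{HL}. So, if $E_0$ is not geometrically stable, it is
an extension of two sheaves of rank $1$ over a separable extension. By the Hodge
index theorem their colengths satisfy $n_1+n_2\le4$. Then $\omega_{E_0}$ is
pulled back from $X^{[n_1]}\times X^{[n_2]}$ and has rank at most $8$.

Thus $E_0$ is geometrically stable, and $\omega_{E_0}$ is pulled back from the
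stable locus of $\calM_0$. As its rank is $10$, the centre of $u'$ on $\calM$ is
the generic point of $\calM_0$. This determines the restriction of $u'$ to
$K(\calM)=K(\calJ^2)$, and so the restriction of $u$ to $K(\check\bbP^5)$. The
same applies to $v$. Therefore $b$ is the generic point of the special fibre.
There $\calJ$ is proper over the base, so $u$ has a centre on $\calJ$. Since
$\nu$ does not vanish, the map from a smooth model of $u$ to $\calJ$ is \'etale
at $u$. Hence $u=v$.

\emph{Step 4. The special fibre.} Step 3 for $u=v$ shows that $J^2$ is
birational to $\calM_0$, and that $\omega_2$ reduces to the form $-\omega_{E_0}$.
Now repeat Step 2 with a divisorial valuation of $k'(J)$. The quadratic
extension is tame, so regularity descends along it. Thus $\omega$ is regular on
all smooth models of $J$.

An $m$-canonical form with this property has no poles on the generic fibre, so
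it is $\varphi\nu^m$ with $\varphi$ a function on the base. By the same
translations, the corresponding form is regular on all smooth models of $J^2$.
So $\varphi$ is regular on the stable locus of $\calM_0$. The complement has
codimension at least $2$, and $\varphi$ is constant.
\end{proof}

\section{Birational maps over the complex numbers}

Let $Z$ be an excellent normal integral scheme. Let $V_1,V_2$ be smooth
quasi-projective $Z$-schemes with geometrically irreducible fibres, and let $f$
be a birational map between their generic fibres. Consider a valuation ring of
the function field of $Z$ with centre $z\in Z$. If, over this ring, $f$ induces
a birational map between the closed fibres, we call that map the \emph{limit}
of $f$. We say that $f$ \emph{specializes} at $z$ to a birational map $f_z$
between the geometric fibres if $f_z$ is its limit for all valuations with
centre $z$.

Composition of valuations shows that specialization is transitive. If $f$
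specializes at $z$ and at a point $z'$ in the closure of $z$, then every limit
of $f_z$ with centre $z'$ is equal to $f_{z'}$.

\begin{lemma}\label{limit}
Suppose that $f$ has a limit for every divisorial valuation with centre $z$,
and that all these limits are defined over the algebraic closure of $k(z)$.
Then $f$ specializes at $z$.
\end{lemma}

\begin{proof}
Choose projective closures of $V_1$ and $V_2$. After a proper birational base
change $Z'\to Z$, the closure $\Gamma$ of the graph of $f$ is flat. The
geometric fibre $D$ of $Z'$ over $z$ is connected, as $Z$ is normal. Each point
of $Z'$ over $z$ is the centre of a divisorial valuation. So, for $e\in D$, the
fibre $\Gamma_e$ has a unique component that dominates either factor. It has
multiplicity one and is the graph of a birational map.

At the generic point of a component of $D$ this graph is constant, by
hypothesis. It is then contained in $\Gamma_e$ for all $e$ in that component.
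As $D$ is connected, the graph is the same for all $e$. Every valuation with
centre $z$ has a centre on $Z'$, and its limit is read off from the flat family
$\Gamma$.
\end{proof}

We recall the Torelli theorem for projective manifolds $V$ of type $OG10$. The
lattice $H^2(V,\bbZ)$ is $U^3\oplus E_8^2\oplus A_2$, and the period map is
surjective. Let $W(V)$ be the group generated by reflections in prime
exceptional divisors. The closed movable cone is a fundamental domain for it on
the positive cone, and it contains the reflections in all roots of $\NS(V)$
\cite{Ma,MO}. A Hodge isometry $H^2(V)\to H^2(V')$ that respects the positive
cones has a unique expression
\begin{equation}\label{torelli}
w\circ f_*,\qquad w\in W(V'),\quad f:V\dto V'\ \text{birational}.
\end{equation}
This combines \cite[Theorem 1.6]{Ma}, the computation of the monodromy group
\cite{On}, and the faithfulness of the action on $H^2$ \cite{MW}.

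Let $\Lambda$ be such a Hodge lattice and $b\in\Lambda$ a Hodge class with
$b^2>0$. There is a $V$ with $H^2(V)\cong\Lambda$ on which $b$ is nef. Its ample
model
$$V(\Lambda,b)=\operatorname{Proj}\bigoplus_mH^0(V,mb)$$
has canonical singularities. By \eqref{torelli}, it is determined by
$(\Lambda,b)$ up to a canonical isomorphism. The ample models of Kuranishi
families therefore glue to a flat projective family over the base of any
variation of such pairs. Over an algebraic base this family is algebraic; see
\cite[Chapter 8]{Vi} and \cite[Chapter 8]{OO}.

For a complex sextic $X$, put $\Lambda(X)=H^2_{\rm prim}(X,\bbZ)^\sharp$, with
$U$ and $\delta$ of type $(1,1)$. It is a Hodge lattice of the above kind. A
\emph{marked sextic} is a complex sextic with a Hodge class $h\in\Lambda(X)$
such that $h^2>0$ and $h\cdot a>0$.

\begin{proposition}\label{complex}
To every Hodge isometry $\gamma:(\Lambda(X),h)\to(\Lambda(X'),h')$ between
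marked sextics one can attach a birational map $f_\gamma:J(X)\dto J(X')$, so
that:
\begin{itemize}
\item[(i)] $f_{\gamma'\gamma}=f_{\gamma'}f_\gamma$;
\item[(ii)] if $\gamma$ is induced by an isomorphism of sextics, so is
$f_\gamma$;
\item[(iii)] for two families of marked sextics over a smooth connected variety
and an isomorphism $\gamma$ of their variations of Hodge structure, there is a
birational map of the generic fibres that specializes to $f_{\gamma(z)}$ at
every closed point $z$.
\end{itemize}
For every complex sextic, $J(X)$ is birational to a manifold of type $OG10$.
\end{proposition}

\begin{proof}
First let $X$ be very general. Then $Y(X)$ has a single node, and we take a
general smoothing of it. For a general cubic fourfold $Y'$, the intermediate
Jacobian fibration has a compactification of type $OG10$ \cite{LSV}, with
$H^2=U\oplus H^4_{\rm prim}(Y')(-1)$ \cite{On,MO}. In the smoothing the
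monodromy is finite, and the limit of this Hodge structure is $\Lambda(X)$
\cite[Section 4.2]{Ha}. By \cite{KLSV}, after a base change the family has a
smooth proper model. Its central fibre is birational to $J(X)$, since $J(X)$ is
not uniruled. So there is a birational map
$$\varphi_X:V(\Lambda(X),a)\dto J(X).$$

The Hodge classes form the lattice $U\oplus\bbZ\delta$. Its isometries that
preserve the positive cone form the triangle group $(2,3,\infty)$, which is
generated by reflections in roots. The Hodge endomorphisms of
$H^2_{\rm prim}(X,\bbQ)$ are scalars. By \eqref{torelli}, $\varphi_X$ is unique
up to the inversion of $J(X)$, which changes the sign of $\omega$. The form
$\omega$ comes from $\omega_X$ by an algebraic correspondence. So
$\varphi_X^*\omega$ is a rational multiple of $\omega_X\in\Lambda(X)^{2,0}$, and
we choose $\varphi_X$ so that this multiple is positive.

A relative Hilbert scheme has countably many components. Hence these uniquely
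determined maps come from a birational map over the generic point of any
\'etale chart of the moduli space of sextics. Apply Lemma \ref{limit} to it,
using the smooth loci of the fibres. Limits exist, because $J(X)$ is never
uniruled, while exceptional divisors over a family with canonical singularities
are uniruled \cite{HM}. They satisfy the second hypothesis, because there are
only countably many birational maps between two manifolds of type $OG10$. This
defines $\varphi_X$ for all sextics, compatibly with isomorphisms and with
specialization.

Next let $(X,h)$ be very general among marked sextics. By \eqref{torelli}, the
identity of $\Lambda(X)$ determines a birational map
$$\psi_X:V(\Lambda(X),h)\dto V(\Lambda(X),a).$$
The moduli space of marked sextics is smooth, and the same argument extends
$\psi_X$ to all its points. Finally $\gamma$ induces an isomorphism
$V(\gamma):V(\Lambda(X),h)\to V(\Lambda(X'),h')$. Put
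$$f_\gamma=\varphi_{X'}\,\psi_{X'}\,V(\gamma)\,\psi_X^{-1}\varphi_X^{-1}.$$
Properties (i) and (ii) are clear, and (iii) follows from transitivity of
specialization.
\end{proof}

\section{Reduction of birational maps}

\begin{lemma}\label{discrete}
Let $k'\supset k$ be algebraically closed. A birational automorphism $f$ of
$J_{k'}$ that preserves $\nu$ up to a scalar is defined over $k$.
\end{lemma}

\begin{proof}
We may assume that $k'$ is uncountable. It suffices to show that $f$ has only
countably many conjugates under $\Aut(k'/k)$.

By the proof of Lemma \ref{rank}, $\Phi$ is birational to an affine bundle over
$X^{[2]}$. So it has no nonconstant map to an abelian variety. The class
$K^2_{\Phi(T)}$ has degree $45$, and the image of the map
$l\mapsto45\,l-K_{\Phi(T)}^2$ from $\Phi$ to $J$ generates the fibres. It
follows that the generic fibre of $\pi$ has no constant quotient, and that $J$
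has trivial Albanese variety.

The birational automorphisms of $J_{k'}$ that preserve the fibration form a
countable group. Indeed, an abelian variety has countably many principal
polarizations. By the Torelli theorem and Lemma \ref{golay}(iii), there are
countably many possibilities for the induced map of the base. For each there
are countably many isomorphisms of the generic fibres as abelian varieties, and
countably many translations, by the Lang--N\'eron theorem. So it is enough to
prove that $f^\tau f^{-1}$ preserves the fibration for each
$\tau\in\Aut(k'/k)$.

Spread $f$ out to a birational automorphism of $J\times S$ over a smooth
$k$-variety $S$ with a nowhere vanishing volume form $\theta$. Pull back by $f$
the prime divisors of $J\times S$ that dominate $S$. We get divisorial
valuations at which $\nu\wedge\theta$ has order $0$. All but finitely many are
divisors of $J\times S$. The restriction of each of the others to $k(J)$ is
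trivial or divisorial.

Choose a normal projective model of $J$, dominating a compactification of $J$,
on which these finitely many divisorial restrictions are divisors. Let $V$ be
its smooth locus. All our valuations have centres on $V\times S$. This variety
is smooth and $\nu\wedge\theta$ is regular on it, by Proposition \ref{unique}.
So $\nu\wedge\theta$ vanishes at every exceptional valuation, and our
valuations are divisors of $V\times S$. Thus every prime divisor of $J_{k'}$
corresponds under $f$ to a divisor of $V_{k'}$.

Let $D$ and $D'$ be the pull-backs to $V_{k'}$ of hyperplanes of
$\check\bbP^5$ under $\pi f$ and $\pi f^\tau$. As the Albanese variety is
trivial, so is the Picard variety, and all divisor classes on $V_{k'}$ are
defined over $k$. Hence $D'-D$ is the divisor of a function. Transported by
$f$, this function has no poles on the generic fibre of $\pi$. So it lies in
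$(\pi f)^*k'(B)$. As $D'$ varies, the ratios of these functions generate
$(\pi f^\tau)^*k'(B)$. By symmetry the two fields are equal.
\end{proof}

\begin{proposition}\label{reduce}
Let $Z$ be the spectrum of an excellent normal local domain, flat over $W$ and
with residue field $k$. Let $\calX_1,\calX_2$ be two deformations of
$(X,H,\rho)$ over $Z$. Then every birational map $f$ between the generic fibres
of $J(\calX_1)$ and $J(\calX_2)$ specializes at the closed point to a birational
automorphism of $J$, which preserves $\omega$ up to a scalar.
\end{proposition}

\begin{proof}
Take a divisorial valuation centred at the closed point and extend its ring to
a ring $R$ as in Proposition \ref{unique}. Both lifts carry the ample class
$mH+\rho$. Write $\omega^{(i)}$ and $v_i$ for their forms and valuations. The
generic fibres are birational to manifolds of type $OG10$, so
$f^*\omega^{(2)}=c\,\omega^{(1)}$ with $c\in K$.

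At the smooth valuation $f^*v_2$, the form $\omega^{(1)}$ is regular and
$c\,\omega^{(1)}$ is nondegenerate. So $c^{-1}\in R$, and by symmetry $c$ is a
unit. Now Proposition \ref{unique} gives $f^*v_2=v_1$. Hence $f$ has a limit,
which preserves $\omega$ up to a scalar. It is defined over $k$ by Lemma
\ref{discrete}, and Lemma \ref{limit} applies.
\end{proof}

\section{Proof of the Main Theorem}

Fix an isomorphism of the algebraic closure of $W[1/3]$ with $\bbC$. A
\emph{lift} in a local $W$-scheme is a local point with values in the ring of
integers of a finite extension of $W[1/3]$. It defines a complex point.

For a primitive sublattice $S\subset N$ containing $H$ and $\rho$, let $Z(S)$
be the henselization at $X$ of the moduli space over $W$ of K3 surfaces with
the line bundles in $S$.

\begin{lemma}\label{normal}
If $S$ has rank $r\le8$, then $Z(S)$ is flat over $W$ and its special fibre is
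normal. In particular $Z(S)$ contains lifts, and it stays normal and integral
over the ring of integers of every finite extension of $W[1/3]$.
\end{lemma}

\begin{proof}
The completion is defined by $r$ equations in $W[[t_1,\dots,t_{20}]]$. For a
fibre $X'$ of finite height, $S$ is primitive in $\Pic(X')\subset N$, and the
map $c_1$ from $\Pic(X')$, tensored with the ground field, to $H^1(\Omega^1)$ is
injective \cite[Section 10]{GK}. So at such a point the special fibre is smooth
of dimension $20-r\ge12$. The supersingular locus has dimension at most $9$
\cite{Og}. Hence the special fibre is a complete intersection of the expected
dimension and is regular in codimension $1$.
\end{proof}

Let $Z_1$ be this space for the saturation of $\bbZ H+\bbZ\rho$. For a lift $y$
in $Z_1$, the surface $X_y$ is a sextic marked by $h$.

\begin{proposition}\label{shimura}
There is a henselian local $W$-scheme $\calD$ with an action of $G$, which
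contains $Z_1$ as a closed subscheme. Each lift $y$ in $\calD$ has a Hodge
lattice $\Lambda_y$, with identifications
$\Lambda_y\otimes\bbZ_l=\calN\otimes\bbZ_l$ for $l\ne3$. Under them the Hodge
classes form a sublattice $\NS(y)\subset\calN$ containing $h$. Moreover:
\begin{itemize}
\item[(i)] $y$ lies in $Z_1$ if and only if $P\subset\NS(y)$, and then
$\Lambda_y=\Lambda(X_y)$;
\item[(ii)] each $g\in G$ gives a Hodge isometry $\Lambda_y\to\Lambda_{gy}$,
which induces $g$ on $\calN\otimes\bbZ_l$.
\end{itemize}
The scheme $\calD$ is a henselization of a scheme of finite type with an action
of $G$, and the $\Lambda_y$ come from an equivariant variation of Hodge
structure on its complex fibre.
\end{proposition}

\begin{proof}
Choose one lift in $Z_1$. In its lattice $\Lambda$, put
$$M=h^\perp,\qquad M_1=(U+\bbZ\delta)^\perp,\qquad M_0=P^\perp .$$
Each has two positive squares, and the $3$-part of its discriminant group is
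$\bbZ/3$, with generator of square $-2/3$. The complements of $M_0$ in $M$ and
in $M_1$ have discriminant prime to $3$.

Let $\calS(M)$, $\calS(M_1)$, $\calS(M_0)$ be the integral models over $W$ of
the orthogonal Shimura varieties \cite{M1}, \cite[Section 4]{AGHM}. The level is
the discriminant kernel at $3$ and a small principal congruence subgroup
elsewhere. Adding a vector $c$ of square $-12$ and passing to an overlattice of
index $3$ makes each lattice unimodular at $3$. Our models are the divisors in
the resulting smooth models on which $c$ is a special endomorphism. Each
$k$-point $x$ has a lattice $L(x)$ of special endomorphisms orthogonal to $c$.
Those that deform to a given lift are its Hodge classes. We use three facts.

\smallskip
(a) The period map from the moduli space of quasi-polarized K3 surfaces of
degree $6$, with level structure, to $\calS(M_1)$ is \'etale. It identifies the
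special endomorphisms with the primitive Picard lattice, compatibly with
cohomology \cite{M2}.

(b) The maps from $\calS(M_0)$ to $\calS(M_1)$ and to $\calS(M)$ identify it,
\'etale locally, with the locus where the complement of $M_0$ deforms as a
lattice of special endomorphisms \cite{M1}, \cite[Section 4]{AGHM}.

(c) The supersingular locus of a smooth model has a Hecke equivariant
Rapoport--Zink uniformization, by the group of spinor similitudes of the space
of special endomorphisms. A point of a component of the Rapoport--Zink space is
determined by its self-dual crystalline lattice in this space tensored with $W$
\cite[Sections 6 and 7]{HP}.

\smallskip
By (a) and (b), $Z_1$ is a henselization of $\calS(M_0)$. Let $x$ be the image
of its closed point in $\calS(M)$, and let $\calD$ be the henselization at $x$.
Gluing $h$ to the Hodge structure on $M$ gives $\Lambda_y$, and (i) follows from
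(b).

We claim that $L(x)$ is the complement of $h$ in $\calN$. It contains
$P\cap h^\perp$ and the complement of $P$ in $\calN$. So it has rank $23$, and
$x$ is supersingular. The claim holds at $3$ because $P\cap h^\perp$ is
unimodular there. It holds at $l\ne3$ because both lattices then give the full
$l$-adic realization.

The $3$-part of the discriminant form of $L(x)\oplus\bbZ c$ is
$\frac23(x_1^2+x_2^2)$, which is anisotropic. So at $3$ this is the whole
special lattice in the smooth model. After tensoring with $W$, the crystalline
lattice lies between it and its dual. The group $G$ is perfect. So it acts
trivially on the discriminant group and has trivial determinant and spinor
norm. Hence it fixes $c$ and the point of the Rapoport--Zink space. By (c), the
Hecke operators defined by $G$ at the primes $l\ne3$ fix $x$ and act on $L(x)$
in the given way. They normalize the level, so they are automorphisms of
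$\calS(M)$. On the complex fibre they only change the level structure. This
gives (ii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Assertions (i) and (ii) follow from Propositions \ref{unique} and
\ref{complex}, applied to a lift in $Z_1$. It remains to construct the action.

If $y$ is a lift in $\calD$ with $gP\subset\NS(y)$, then $g^{-1}y$ lies in
$Z_1$. Put $X_{g,y}=X_{g^{-1}y}$. This is a lift of $X$, and $g$ gives a Hodge
isometry $\Lambda(X_{g,y})\to\Lambda_y$ preserving $h$.

Call $y$ \emph{adapted} to a set $I\subset G$ if $\NS(y)$ contains the
saturation of $\sum_{g\in I}gP$ in $\calN$. Suppose $1\in I$ and $\#I\le3$. All
the lattices $gP$ contain $h$, so this saturation has rank at most $10$. Its
intersection with $N_H$ has rank at most $7$. Adding $H$ and saturating gives a
sublattice $S_I\subset N$ of rank at most $8$. Over $\bbZ_3$ we have
$N=\bbZ H\oplus N_H$ and $\calN=U\oplus\bbZ\delta\oplus N_H$, and specialization
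of Hodge classes has saturated image at all other primes. So the adapted lifts
are exactly the lifts in $Z(S_I)$. By Lemma \ref{normal} and translation by $G$,
adapted lifts exist for any three elements of $G$.

For $y$ adapted to $\{g,g'\}$, the isometry
$\Lambda(X_{g',y})\to\Lambda_y\to\Lambda(X_{g,y})$ gives a birational map
$$f_{g,g'}(y):J(X_{g',y})\dto J(X_{g,y})$$
by Proposition \ref{complex}. It is defined over a finite extension of
$W[1/3]$. By Proposition \ref{reduce}, it reduces to a birational automorphism
$\bar f_{g,g'}$ of $J$.

We claim that $\bar f_{g,g'}$ does not depend on $y$. We may assume $g=1$. Let
$Z=Z(S_I)$ with $I=\{1,g'\}$. The lifts are dense in the reduced scheme $Z$, so
both $Z$ and $g'^{-1}Z$ lie in $Z_1$. We get two deformations of $(X,H,\rho)$
over $Z$. They descend to a scheme of finite type, together with the
isomorphism of their variations of Hodge structure. By Proposition
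\ref{complex}(iii), after a finite extension of $W[1/3]$, there is a birational
map $f$ over the generic point of $Z$ that specializes to every $f_{1,g'}(y)$.
After this extension $Z$ is still normal and integral, by Lemma \ref{normal}.
By Proposition \ref{reduce}, $f$ specializes at the closed point. By
transitivity, this specialization is the reduction of every $f_{1,g'}(y)$. This
proves the claim.

By construction $\bar f_{g''g,g''g'}=\bar f_{g,g'}$. A lift adapted to
$\{g,g',g''\}$ and Proposition \ref{complex}(i) give
$\bar f_{g,g'}\bar f_{g',g''}=\bar f_{g,g''}$. Therefore
$$\bar f_{1,g}\,\bar f_{1,g'}=\bar f_{1,g}\,\bar f_{g,gg'}=\bar f_{1,gg'},$$
and $g\mapsto\bar f_{1,g}$ is an action of $G$ on $J$. It multiplies $\omega$ by
a character, which is trivial because $G$ is perfect.

Since $G$ is simple, it remains to find one element that acts nontrivially.
Take the element $s$ of Lemma \ref{lattice}. It fixes $P$ pointwise, so every
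lift $y$ in $Z_1$ is adapted to $\{1,s\}$. The isometry
$\Lambda(X_{s,y})\to\Lambda(X_y)$ fixes $U$, $\delta$ and $\rho$, and it respects
the discriminant groups. So it comes from a Hodge isometry of the cohomology of
the two K3 surfaces that preserves $H$ and $\rho$, and hence an ample class. By
the Torelli theorem, this is induced by an isomorphism. By the theorem of
Matsusaka and Mumford, the isomorphism reduces to an automorphism $\iota$ of
$(X,H)$, which acts on $N_H$ as $s$. By Proposition \ref{complex}(ii),
$\bar f_{1,s}$ is induced by $\iota$. As $\iota\ne1$, it does not act on
$H^0(X,H)$ by a scalar. So it acts nontrivially on the space of cubics
$c+\lambda q$, which is the base of $J$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
The seven groups are subgroups of $\Co_3$ \cite[Chapter 10]{CS}. A finite group
of birational automorphisms acts regularly on a dense open subset. Suppose that
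$\Co_3$ acts birationally on a complex manifold $V$ of type $OG10$. Being
perfect, it fixes $H^{2,0}$ and $H^{0,2}$, whose complement in $H^2(V,\bbC)$ has
dimension $22$. The smallest nontrivial representation of $\Co_3$ has dimension
$23$. So the action on $H^2$ is trivial, and by \cite{MW} so is the action on
$V$.
\end{proof}

\begin{remark}
Adler \cite{Ad} found that in characteristic $3$ the group $M_{11}$ preserves
the Klein cubic modulo cubes. This gives visible automorphisms of $J$ that
preserve $\pi$. We have not used them, and we have not compared them with the
subgroups $M_{11}$ of our $\Co_3$.
\end{remark}

\begin{remark}
We do not know whether $J$ has a smooth projective symplectic model. We expect
that it does, with Picard lattice $\calN$. That lattice has discriminant $-3$,
the same as the second cohomology of a complex manifold of type $OG10$. It
would thus be the analogue of a supersingular K3 surface of Artin invariant
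$0$, which does not exist.
\end{remark}

\end{document}
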